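# Approximation Schemes for Packing Arbitrary Convex Polygons

Claude

*Autonomous unpublished manuscript*

**Abstract.** For packing convex polygons into a container of minimum area, only constant-factor approximations were known. We give an efficient polynomial-time approximation scheme when the polygons may be rotated, and a quasi-polynomial scheme when they may only be translated. The container may be a rectangle or an arbitrary convex set, and no fatness is assumed. With rotations, we also compute in polynomial time a knapsack packing of optimal profit in a knapsack enlarged by a factor 1+ε. The previous algorithm took quasi-polynomial time.

## 1. Introduction

A *polygon* is always convex and has positive area. The input is a set of n rational polygons, called *items*, and L is the input length. A packing places the items with disjoint interiors. In the *rigid model* items may be rotated and translated. In the *translational model* they may only be translated.

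### Previous results

**Smallest containers.** Alt, de Berg and Knauer [4] gave constant-factor approximations for the minimum-area rectangle and the minimum-area convex container under translations. The best ratios for rectangles are due to Kurpisz and Suter [13]: 9.45 for area, 3.75+ε for perimeter, and 3.56+ε for the smallest square. In the rigid model too, only constant factors were known; see the November 2026 summary in [1, Table 1]. For non-convex star-shaped pieces, the minimum-area convex container is APX-hard in both models [2].

**Enlarged containers.** Merino and Wiese [15] studied the rigid model with one square knapsack that may be enlarged by a factor 1+ε. They obtained a constant fraction of the optimal profit in polynomial time, and the optimal profit in quasi-polynomial time. Polynomial-time schemes were known for axis-parallel rectangles [5, 11] and for fat objects [3, 7].

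### New results

**Theorem 1 (rigid model).** Given items with nonnegative profits, a polygon Q, an integer b and ε>0, one can compute in time $f(\varepsilon)L^{O(1)}$ a packing into b copies of (1+ε)Q whose profit is at least that of every packing into b copies of Q. The computed motions are rational.

In particular, bin packing of arbitrary convex polygons can be done with the optimal number of bins, each enlarged by 1+ε.

**Theorem 2 (translational model).** Given items, a polygon Q and fixed ε>0, one can in time $2^{(\log n)^{O_\varepsilon(1)}}L^{O(1)}$ either pack all items into (1+ε)Q or correctly report that they cannot be packed into Q.

**Corollary 3.** Consider packing all items into an axis-parallel rectangle of minimum area, an axis-parallel rectangle of minimum perimeter, a smallest axis-parallel square, or a convex container of minimum area. Each problem has a (1+ε)-approximation that runs in time $f(\varepsilon)L^{O(1)}$ in the rigid model, and one that runs in quasi-polynomial time in the translational model.

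Corollary 3 involves no resource augmentation. The function f is computable but enormous. We do not obtain polynomial time for translations, and that question remains open.

### Method

We build on the key idea of Dell'Arriva, de Oliveira Silva and Miyazawa [9]. They turn a packing into a hierarchy of nested containers. They then find the hierarchy with one configuration program, whose levels interact only through the number of reserved child containers.

Their containers are squares, and their objects must have area Ω(diam²). That fails for needles, of which a square can hold arbitrarily many, in arbitrarily many directions. Our main new tool, Lemma 7, shows that pushing needles apart very slightly groups them into nested *convex* containers with few children each.

We also use grid shifting [12], sorting by slope [4], arc-flow formulations [16], and the repacking of leftovers of small area [15]. A grid hierarchy for slightly shrunken convex polygons appears in Wiese's work on independent sets [17].

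## 2. Preliminaries

We take ε rational and small, and prove the results with 1+O(ε) in place of 1+ε. Constants in enlargement factors are absolute. Constants in counting bounds may depend on ε.

Write |X| for area, and $X\preceq Y$ if a translate of X lies in Y. We say X *fits in* Y if a motion allowed by the model maps X into Y. By convexity, $S\preceq\eta X$ implies $X+S\preceq(1+\eta)X$. Also
$$|X|\le \operatorname{diam}(X)\operatorname{width}(X)\le 2|X|. \tag{1}$$

A *spine* of X joins a leftmost point to a rightmost point. Consider the smallest parallelogram around X with two vertical sides and two sides parallel to the spine. It has area at most 2|X|. The length of its vertical sides, the *thickness* of X, is at most twice the longest vertical chord of X.

Besides John's ellipse theorem, we use four published facts.

* **(T1)** [10] For any direction, finitely many polygons with disjoint interiors can be numbered so that every line in that direction meets their interiors in increasing order.
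* **(T2)** [14] A mixed-integer linear program with p integer variables can be solved in time g(p) times a fixed polynomial in its size.
* **(T3)** [6] A system of polynomial inequalities of bounded degree in a bounded number of variables can be decided in polynomial time, with an algebraic solution if one exists. This lets us test whether one polygon fits in another.
* **(T4)** [8] Next-Fit Decreasing Height packs rectangles of total area a, widths at most β and heights at most ℓ on shelves in a rectangle of width β and height ℓ+2a/β.

**Lemma 4 (making room).**

(a) Let $X_1,\dots,X_r$ be packed in Q, let u be a vector, and let $t_i\ge0$. Then the polygons $X_i+[0,t_i]u$ can be packed in $Q+[0,\sum t_i]u$ by translations parallel to u.

(b) If a rectangle G satisfies $G\preceq\eta Q$, then Q and G can be packed by translations in (1+η)Q.

*Proof.* (a) Number the polygons by (T1) and shift the i-th by $(t_1+\dots+t_{i-1})u$. On every line parallel to u, the sections stay in order and do not overlap.

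(b) Choose coordinates so that G is axis-parallel with the origin on its left side. Let p be a rightmost point of Q. Then Q and p+G have disjoint interiors and lie in Q+G. ∎

**Lemma 5 (snapping).** Let X have x-extent ℓ and spine vector s. Consider a grid of vertical lines with spacing g. There is a polygon $\hat X$ with all vertices on these lines and $X\subseteq\hat X\subseteq X+(g/\ell)[-s,s]$.

*Proof.* Take the convex hull of the intersections of $X+(g/\ell)[-s,s]$ with the lines. For p∈X, the segment $p+(g/\ell)[-s,s]$ meets the lines on both sides of p, so the hull contains p. ∎

## 3. The structure theorem

A *layout* is a polygon C, the *container*, together with polygons in C that have disjoint interiors, the *slots*. It has *span* at most k if all vertices of the container and the slots lie on k+1 equally spaced parallel lines.

A *layout tree* is a rooted tree whose leaves are polygons and whose internal nodes are layouts. The *body* of a node is its polygon or its container. Every child has its own slot in its parent, and its body fits in that slot. Composing these motions packs the leaves into the root body.

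A layout tree is *c-good* for Q if every layout at depth t has

* span at most c,
* at most $(t+2)^c$ slots, and
* a container of area at most $c\,2^{-t/c}|Q|$.

**Theorem 6.** For every ζ∈(0,1) there is a computable integer c with the following property. From any packing in a polygon Q one can remove polygons of total area at most ζ|Q| so that the rest are the leaves of a c-good layout tree. The tree uses only translations, and its root body is $\preceq(1+\zeta)Q$.

### 3.1 Stacks and bands

Call a tree edge *halving* if the child's body has at most half the area of the parent's body.

A *stack* is a family of trapezoids with disjoint interiors, vertical parallel sides, and a common x-range. One vertical side may be a point. The convex hull of consecutive members is again such a trapezoid.

Choose a member such that the hull of the members below it, and the hull of those above it, each have at most half the area of the whole hull. Use these at most three trapezoids as slots in the whole hull, and recurse. We call the result the *balanced tree* of the stack. Its layouts have span 1 and at most three slots. Every edge not entering a leaf is halving.

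A *slab polygon* is a polygon whose vertices have integer x-coordinates. A *frontier* over an integer interval is a function that is affine on each open interval (i,i+1). It may jump at integers. For frontiers F≤G, the *band* [F,G] is the closed region between their graphs.

Suppose slab polygons are packed in [F,G]. Number them $X_1,X_2,\dots$ from bottom to top by (T1). Put $F_0=F$. Let $F_q$ equal the upper boundary of $X_q$ on its x-range, and $F_{q-1}$ elsewhere. Then
$$F_0\le F_1\le\dots\le G,\qquad X_q\subseteq[F_{q-1},F_q]. \tag{2}$$

**Lemma 7 (straightening).** Let R≥1 be an integer and $K_k=(10R)^k$. Let slab polygons be packed in a band [F,G] of area V over an interval of length k. Then they can be partitioned into the leaf sets of at most $K_k$ layout trees, using only translations, such that:

1. the root bodies are slab polygons that can be packed by vertical translations in $[F,\,G+8k^3V/R]$;
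2. every layout has span at most k and at most $K_k$ slots;
3. every root-to-leaf path has at most 2k edges that are not halving.

*Proof.* We use induction on k. For k=1 the polygons form a stack, and we take its balanced tree. Let k≥2 and let the interval be [0,k].

*Blocks.* Scan the polygons in the order of (2). Close a *block* as soon as each of the lines x=1,…,k−1 meets the interior of some polygon of the block. This gives consecutive complete blocks and possibly one incomplete block at the end. By (2), each block has its own band, and these bands have total area at most V.

*Each block reduces to few trees.* Consider a block with band [E,E′] of area v. Without its last polygon, the block leaves some line x=i uncrossed, where 0<i<k. Apply induction to the polygons left of that line and to those right of it, in the band below the last polygon. Then lift the last polygon by $8(k-1)^3v/R$.

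The block now consists of at most $2K_{k-1}+1\le3K_{k-1}$ trees. Their root bodies are packed in $[E,\,E'+8(k-1)^3v/R]$. Lift all later blocks by the same amount.

*A complete block is almost straight.* We claim that for a complete block with original band [E,E′] of area v, there is an affine function φ with
$$|E'-\varphi|\le4k^2v\quad\text{on }[0,k]. \tag{3}$$

The function E′−E is nonnegative and affine on each unit interval, so E′−E≤2v everywhere. For each i=1,…,k−1, some polygon of the block contains a segment over [i−1,i+1]. Let $\varphi_i$ be the affine function whose graph contains this segment. Then $|E'-\varphi_i|\le2v$ over that interval.

Over (i,i+1), the graphs of both $\varphi_i$ and $\varphi_{i+1}$ lie in the band, so they differ by at most 2v there. Being affine, they differ by at most 4kv on [0,k]. Hence $|E'-\varphi_1|\le4k(k-2)v+2v\le4k^2v$, which proves (3).

By (3), lifting all later blocks by a further $8k^2v$ makes room for a straight segment over [0,k] that separates them from this block and all earlier ones. Call this a *cut* after the block.

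*Choosing the cuts.* Divide the complete blocks into consecutive groups of R, leaving fewer than R over. In each group, cut after the block whose original band has the least area. The cuts cost a total lift of at most $8k^2V/R$. All lifts together are therefore at most
$$8\big((k-1)^3+k^2\big)V/R\le 8k^3V/R.$$

The region between two consecutive cuts is a trapezoid holding at most 2R blocks. Make it a layout whose slots are the root bodies of their at most $6RK_{k-1}$ trees. These trapezoids form a stack, which we join by its balanced tree.

At most 3R blocks lie outside this stack. So at most $1+9RK_{k-1}\le K_k$ trees remain. Each path has gained at most two non-halving edges, one entering and one leaving a trapezoid between cuts. ∎

### 3.2 Proof of Theorem 6

Let M=⌈20/ζ⌉ and $m=M^{2M+2}$. Scale the packing by 1+2/M. For each original polygon P with spine vector s, this gives a placement of $P^+=P+\frac1M[-s,s]$. The placements have disjoint interiors and lie in $Q_1=(1+2/M)Q$. Choose units so that $Q_1$ has x-extent 1.

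*Levels.* Choose a∈{1,…,M} uniformly and put $g_j=M^{-2a-1-2Mj}$ for j≥0. Let *grid j* consist of vertical lines with spacing $g_j$. All grids share an offset chosen uniformly from $[0,g_0)$, so they are nested.

Remove P if its x-extent ℓ lies in $(g_j/M,\,Mg_j]$ for some j. These intervals are disjoint for different pairs (a,j), so this has probability at most 1/M.

Otherwise the *level* of P is the least j with $\ell>Mg_j$. If j≥1, then $\ell\le g_{j-1}/M$. In that case remove P if $P^+$ meets grid j−1, which has probability at most 2/M.

Fix an outcome that removes area at most 3|Q|/M≤ζ|Q|. Using Lemma 5, replace each remaining P by a polygon $\hat P\subseteq P^+$ with vertices on the grid of its level.

*Cells.* The *cell* of level 0 is $Q_1$ snapped to grid 0. Suppose a level-j cell has been defined, with vertices on grid j, and holds polygons of level at least j.

Between two consecutive lines of grid j, the part of the cell outside its level-j polygons consists of trapezoids. Every deeper polygon avoids grid j, so it lies in one such trapezoid. The trapezoids that contain a polygon are the cells of level j+1.

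Thus a level-j cell covers at most m slabs of grid j. It contains a packing of level-j polygons and level-(j+1) cells, all with vertices on grid j.

*The tree.* Put $\eta_j=1/(M(j+1)^2)$. Apply Lemma 7 to the packing in each level-j cell C, with $g_j$ as the horizontal unit and $R_j=8m^4/\eta_j$.

Let h be the length of the longest vertical chord of C. Then V≤mh, so the lift is at most $\eta_jh$. We obtain a layout whose slots are the root bodies from Lemma 7 and whose container is
$$C+\{0\}\times[0,\eta_jh]\ \preceq\ (1+\eta_j)C.$$

Scale all layouts of level j by $\prod_{i>j}(1+\eta_i)$. The container built for a level-(j+1) cell now fits in the slot reserved for that cell. So all the trees join into one layout tree, and each original P fits in the slot of $\hat P$. The root body is $\preceq e^{2/M}(1+2g_0)Q_1\preceq(1+\zeta)Q$.

*Goodness.* Consider a layout of level j and depth t, so j≤t. It has span at most m and at most $(10R_j)^m=(t+2)^{O(1)}$ slots. Its area satisfies two bounds.

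* A cell of level j≥1 has x-extent $g_{j-1}\le2^{-j}$. So the area is $O(2^{-j})|Q|$.
* At most (2m+1)(j+1) edges above the layout are not halving. So the area is $O(2^{(2m+1)(j+1)-t})|Q|$.

Use the first bound if j+1≥t/(4m+2), and the second otherwise. In both cases the area is $O(2^{-t/(4m+2)})|Q|$. ∎

## 4. The configuration program

Fix a rational ζ≤1/20 and an integer c. Put
$$\eta_t=\frac{\zeta}{(t+1)^2},\qquad N_t=\Big\lceil\frac{8(t+2)^c}{\eta_t}\Big\rceil,\qquad\delta_t=\frac{\eta_t}{180N_t^2}.$$

A *t-polygon* is a polygon with vertices in $\Gamma_t=\{0,\dots,c\}\times\{0,\dots,2N_t\}$. It has at most 2c+2 vertices, so there are $(t+2)^{O(1)}$ t-polygons. Each has area at least 1/2 and perimeter at most $6N_t$, so it contains a disk of radius $1/(12N_t)$. The set $\Gamma_t$ has diameter at most $3N_t$.

A *base matrix* is
$$B=\begin{pmatrix}1&0\\ \theta&1\end{pmatrix}\begin{pmatrix}2^{-i}&0\\0&2^{-j}\end{pmatrix},\qquad i\le j\text{ integers},\quad\theta\in2^{i-j}\mathbb Z\cap[-1,1].$$
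In the rigid model we allow only θ=0. In the translational model we also allow swapping the two rows of B.

Every invertible matrix T can be written as
$$T=OBW_0,\qquad\|W_0\|\le4,\quad\|W_0^{-1}\|\le4, \tag{4}$$
where O is a rotation in the rigid model and the identity in the translational model.

To see this, swap rows if needed so that the rows of T satisfy $|r_1|\ge|r_2|$. In the rigid model, use the singular value decomposition instead, and rotate so that the rows are also orthogonal. Write $r_2=\theta^*r_1+r^\perp$ with $r^\perp\perp r_1$.

Choose i and j so that $2^i|r_1|$ and $2^j|r^\perp|$ lie in [1,2). Let θ be the allowed value nearest to $\theta^*$. The rows of $W_0$ are then $2^ir_1$ and $2^j(r_2-\theta r_1)$. Their norms are below 2 and 3, and $|\det W_0|\ge1$. This gives (4).

A *t-frame* is a matrix A=BW, where B is a base matrix, W has entries in $\delta_t\mathbb Z$, and $\|W\|,\|W^{-1}\|\le5$.

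**Lemma 8 (discretization).** In a c-good tree, every layout at depth t can be replaced by the image, under a t-frame, of a layout of t-polygons. The result is a layout tree with the same leaves, and each new container fits in $e^{6\zeta}$ times the old one.

*Proof.* Consider a layout at depth t with container C and r slots. We drop the subscript t from η, N and δ. Choose affine coordinates in which its lines are x=0,1,…, the spine of C is horizontal, and the y-range of C is [1,N+1]. Then C has a vertical chord of length at least N/2.

By Lemma 4(a), we can add a vertical segment of length 2 to every slot if we add one of length 2r to C. Each enlarged slot contains a lattice polygon that contains a translate of the old slot: shift the slot up by 1 and replace each vertex by the lattice points just above and below it.

Round the container outward in the same way. This gives a layout of t-polygons with slots $S'\succeq S$ and container C′. Since 2r+2≤ηN/2, we have $C'\preceq(1+\eta)C$.

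Let $A_0$ be the linear map back to the original coordinates. Put $\mu_t=\prod_{s\ge t}(1+\eta_s)^3\le e^{6\zeta}$. Apply (4) to $T=(1+\eta)\mu_{t+1}A_0$, and round the entries of $W_0$ to the nearest multiples of δ. This gives a t-frame A with OA=TU, where $\|U^{\pm1}-I\|\le5\delta$.

The maps $U^{\pm1}$ move each point of a t-polygon X by at most 15δN=η/(12N). Hence $U^{\pm1}X\preceq(1+\eta)X$.

It follows that, in the original coordinates, the new container AC′ fits in $\mu_tC$, and $\mu_{t+1}S$ fits in the new slot AS′. So after all replacements every child still fits in its slot. ∎

### Types

Let $Q^+=(1+O(\varepsilon))Q\preceq 2Q$ be the enlarged bin, to be specified in each application. A *type* is a triple τ=(t,A,C) of a depth, a t-frame and a t-polygon, whose *body* AC fits in $Q^+$ and satisfies
$$\zeta|Q|/n\le|AC|\le2c\,2^{-t/c}|Q|.$$
Write |τ|=|AC|. Every type has depth O(log n).

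Suppose $|\tau|\ge2^{-k}|Q|$ with k≥0. Then t=O(k+1). The singular values of A are within absolute constant factors of $2^{-i}$ and $2^{-j}$. Since C contains a disk of radius $1/(12N_t)$ and has area at most $2N_t^2$, we have
$$2^{-i}=O(N_t)\operatorname{diam}Q,\qquad2^{-j}=O(N_t)\operatorname{width}Q,\qquad2^{-i-j}=\Omega(2^{-k}|Q|/N_t^2).$$
By (1), each of i and j has only O(k+1) possible values. Therefore:

> **(∗)** Apart from the choice of θ, there are only $(k+2)^{O(1)}$ types of area at least $2^{-k}|Q|$.

### Layouts as paths

A type may have too many layouts to list, so we encode them as paths in an acyclic graph $D_\tau$.

Its vertices are the frontiers between the lower and upper boundaries of C that follow, on each unit interval, a line through two points of $\Gamma_t$. For distinct frontiers F≤G there is one unlabelled arc from F to G. There is also one arc labelled S for every t-polygon S⊆[F,G]. The graph has $(t+2)^{O(1)}$ arcs.

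The labels on any path from the lower boundary to the upper boundary form a layout in C. By (2), every layout of t-polygons in C arises in this way.

### The program

For each type τ we choose a flow in $D_\tau$ from the lower to the upper boundary. Its value $x_\tau\le n$ counts the containers of type τ.

A *slot type* is a pair σ=(τ,S). Its capacity cap(σ) is the total flow on the arcs of $D_\tau$ labelled S. There is one more slot type, the *bin*, with capacity b.

Let o be an item or a type. A variable $y_{o,\sigma}\ge0$ counts assignments of o to σ. For σ=((t,A,C),S), it exists when the body of o fits in AS and o is an item or a type of depth t+1. For the bin, it exists when o is a type of depth 0. The program is
$$\begin{aligned}\text{maximize }&\sum_{P,\sigma}\operatorname{profit}(P)\,y_{P,\sigma}\\ \text{subject to }&\sum_\sigma y_{P,\sigma}\le1&&\text{for every item }P,\\&\sum_\sigma y_{\tau,\sigma}=x_\tau&&\text{for every type }\tau,\\&\sum_oy_{o,\sigma}\le\operatorname{cap}(\sigma)&&\text{for every slot type }\sigma.\end{aligned}\tag{IP}$$

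An integral solution gives a packing into b copies of $Q^+$. Decompose the flows into paths and hand out the slots according to y. The depths prevent cycles.

For the converse, call an item *tiny* if its area is below ζ|Q|/n. Tiny items have total area at most ζ|Q|. Take at most b trees produced by Lemma 8, with distinct items as leaves and root bodies that fit in $Q^+$. Delete the tiny leaves and all layouts with no leaf below them. Every remaining layout has a type, and each depth has at most n layouts. Counting them gives an integral solution.

## 5. The rigid model

### 5.1 Rounding

**Lemma 9.** In the rigid model, one can find in time $f(\varepsilon)L^{O(1)}$ a set Y of items whose profit is at least the optimum of (IP). One can also pack Y into b copies of $Q^+$, except for items of total area at most 2ζ|Q|.

*Proof.* Here θ=0. By (∗), the graphs of all types of area at least $2^{-k}|Q|$ have at most $(k+2)^{c'}$ arcs in total, for a computable c′. In particular, (IP) has $n(\log n)^{O(1)}\le f(\varepsilon)n^2$ variables. Choose $k_0$ with
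$$\sum_{k>k_0}(k+2)^{c'}2^{1-k}\le\zeta.$$
Call a type *large* if $|\tau|\ge2^{-k_0}|Q|$, and *small* otherwise. Every small type has area at most ζ|Q|.

Require integrality only for the flows of large types. The number of these variables depends only on ζ and c, so (T2) solves the relaxation. Let p be its value.

Decompose the flow in each $D_\tau$ into at most as many weighted paths as $D_\tau$ has arcs. Use integral weights for large types. Round every weight up, and create that many *copies* of the corresponding layout. Let $\hat x_\tau$ be the number of copies of type τ. No capacity has decreased, and
$$\sum_\tau(\hat x_\tau-x_\tau)|\tau|\le\zeta|Q|. \tag{5}$$

Now consider a transportation problem in which every item and every copy has supply 1. The sinks are:

* the slot types, with their new integer capacities, and with the same permitted assignments as in (IP);
* a sink *rejected*, open to items;
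* a sink *loose*, open to copies of small types.

Assign the items according to y and reject the remainder. Let each copy of type τ send $y_{\tau,\sigma}/\hat x_\tau$ to σ and the remainder to *loose*. This fractional solution has profit p. By (5), its loose area is at most ζ|Q|.

Compute a vertex solution that minimizes loose area subject to profit at least p. Only one constraint has been added to the transportation polytope, so the solution is a vertex of that polytope or lies on one of its edges.

The two ends of such an edge are integral and differ by one unit of flow around a simple cycle of the network. That cycle visits *loose* at most once. Move to the end with the larger profit. At most one copy increases its loose share, so the loose area is now at most 2ζ|Q|.

Let Y be the set of items not rejected. Handing out slots gives layout trees whose roots are either in bins or loose. The items below loose roots have total area at most 2ζ|Q|. ∎

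### 5.2 Boxes for leftovers

A long needle need not fit in the margin between Q and (1+ε)Q. We therefore reserve space for leftovers inside the packing.

By John's theorem, Q contains a rectangle of area at least |Q|/(2π). By trying side lengths that are powers of two, we find a rectangle of area at least |Q|/30 that fits in Q. Choose units so that it is 1×h with h≤1. For the analysis, regard it as axis-parallel.

For each item P, compute rationals $\ell_P$ and $w_P$ that overestimate its diameter and width by a factor of at most 1+ε. Then P fits in an $\ell_P\times w_P$ rectangle, and $\ell_Pw_P\le3|P|$ by (1).

Call P *light* if $|P|\le\varepsilon^2h$. A light item is *long* if $\ell_P>\varepsilon$, and *short* otherwise.

For α≥ε and β≥εh, the two *(α,β)-boxes* are the rectangles α×3εh and 7ε×β. Neither is light. A light item is *admissible* if it is long with $\ell_P\le\alpha$, or short with $w_P\le\beta$.

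**Lemma 10.**

(a) Admissible items of total area at most $\varepsilon^2h$ can be packed into the two boxes in polynomial time.

(b) Let a set X be packed into copies of ρQ, where ρ≥1. Let α≥ε and β≥εh be the least values that make all light items of X admissible. Then X and the two boxes can be packed into the same number of copies of (1+O(ε))ρQ.

*Proof.* (a) The long items have $\sum w_P\le3\varepsilon h$, so their rectangles can be piled in the first box. By (T4), the rectangles of the short items fit on shelves of width β and total height at most $\varepsilon+6\varepsilon^2h/\beta\le7\varepsilon$.

(b) Scale the packing by 1+ε.

If α>ε, then $\alpha=\ell_P$ for a long item P, and $w_P\le3\varepsilon h$. The scaled copy of P contains a segment of length α. Use Lemma 4(a) twice to add a square of side 6εh to this copy. The result contains an α×6εh rectangle, which holds both P and the first box.

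If β>εh, then $\beta=w_P$ for a short item P. Its scaled copy has y-extent at least β and x-extent at most 2ε. Use Lemma 4(a) to add a horizontal segment of length 10ε. The result contains an 8ε×β rectangle, which holds both P and the second box.

The square and the segment are both $\preceq10\varepsilon Q$. Finally, if α=ε or β=εh, the corresponding box is $\preceq7\varepsilon Q$ and Lemma 4(b) applies. ∎

### 5.3 Proof of Theorem 1

Put $\zeta=\varepsilon^2/200$. Let X be the item set of an optimal solution, and let α and β be its values in Lemma 10(b). There are O(n²) possible pairs. We try them all and keep the best run that produces a valid packing.

Consider the correct pair. Delete the light items that are not admissible; none of them is in X. Add the two boxes as items, each with a profit larger than the total profit of the original items. From now on n includes the boxes. Form (IP) for the non-tiny items.

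*The program has a good solution.* By Lemma 10(b), X and the two boxes can be packed into b copies of (1+O(ε))Q. Apply Lemma 10(b) again to each bin separately, giving that bin two *private* boxes. The bins are still of the form (1+O(ε))Q, and have area at most 2|Q|.

Apply Theorem 6 to each bin. The removed polygons have total area at most $2\zeta|Q|\le\varepsilon^2h$. Hence they are light, no box is removed, and Lemma 10(a) packs them into the private boxes of that bin.

After extending the rectangles, the packing in the first box is a stack. The packing in the second is a stack of shelves, each of which is a stack in the perpendicular direction. Replace the private boxes by the corresponding balanced trees. On any path in these trees at most two edges are not halving, so the whole trees remain good for a larger constant c.

Now apply Lemma 8, and choose $Q^+=(1+O(\varepsilon))Q$ large enough for the resulting roots. Then (IP) has an integral solution containing the two added boxes and every non-tiny item of X.

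*The algorithm.* Apply Lemma 9. The set Y must contain both boxes, because of their profit. Hence the original items of Y, together with all tiny items, have profit at least that of X.

The tiny items and the unpacked items of Y have total area at most $3\zeta|Q|\le\varepsilon^2h$. So they are all light, hence admissible, and both boxes have been packed. Put these items into the boxes by Lemma 10(a).

*Rational output.* Each item's motion is a composition of O(log n) algebraic motions given by (T3). Scale the packing once more by 1+ε. Each item then has a clearance of ε times its inradius, which is at least $\varepsilon2^{-L^{O(1)}}$. Rational rotations are dense and can be computed to any precision. We may therefore replace every motion by a rational one of polynomial bit length. ∎

## 6. The translational model

Apply a rational affine map that sends a largest triangle on the vertices of Q to (0,0), (2,0), (0,2). By maximality, Q then lies in the triangle (2,2), (−2,2), (2,−2). So Q contains the unit square, has x- and y-extent at most 4, and has area at most 8.

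### 6.1 Packing almost all of the area

**Lemma 11.** Let Q contain the unit square and have x- and y-extent at most 5. Suppose all items can be packed in Q. For fixed ζ, one can pack all but a total area of O(ζ) into (1+O(ζ))Q in time $2^{(\log n)^{O(1)}}L^{O(1)}$. Both constants in O(ζ) are absolute.

*Proof.* Use (IP) with b=1, with $Q^+=(1+O(\zeta))Q$, and with area as profit. Theorem 6 and Lemma 8 give a solution tree that omits area O(ζ). Its depth is at most some D=O(log n), and its layouts have at most $K=(\log n)^{O(1)}$ slots.

*Pruning.* Put Λ=K(D+1)/ζ. Delete every subtree whose root body has less than 1/Λ times the area of its parent's body. The bodies at any one depth can be packed in $Q^+$, so this loses area at most $\zeta|Q^+|$.

We may therefore omit every variable $y_{o,(\tau,S)}$ for which o has area below |τ|/Λ. It remains to solve this restricted program exactly. Since |i| and |j| are O(log n), it has $n^{O(1)}$ variables. Each lies in {0,…,n}.

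*Ordering the variables.* Give each variable a *time* in [0,π). For $y_{o,\sigma}$, the time is the direction of a fixed diameter of the body of o. For a flow variable of τ, it is the direction of a fixed diameter of the body of τ. Sort the variables by time, keeping the variables of each item together.

Call a constraint *open* at a position in this order if it has variables on both sides of the position. We claim that only $(\log n)^{O(1)}$ constraints are open at any position.

At most one item constraint is open, and there is one bin constraint. Every other constraint belongs to one type τ=(t,A,C): it concerns the flow, the number of copies, or the slots of τ. Each type has $(\log n)^{O(1)}$ constraints.

The time of any variable in these constraints is the direction of a diameter vector d of some polygon $Z\preceq AC$ with |Z|≥|AC|/Λ. By (1),
$$|d|\ge\frac{|Z|}{\operatorname{width}(AC)}\ge\frac{\operatorname{diam}(AC)}{2\Lambda}\ge\frac{2^{-i}}{60\Lambda N_t}.$$

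Also d=BWz for some z with $|z|\le3N_t$. So d differs from a multiple of (1,θ) by a vector of length at most $15N_t2^{-j}$. If the rows of B are swapped, read (θ,1) here. Hence all these times lie in an arc of directions around (1,θ) of radius $2^{i-j}(\log n)^{O(1)}$.

For fixed i and j, the centres of these arcs are $\Omega(2^{i-j})$ apart. By (∗), each direction thus lies in the arcs of only $(\log n)^{O(1)}$ types. A constraint of τ can be open only if the arc of τ contains the current time or the direction 0. This proves the claim.

*Dynamic program.* Fix the variables in order. The state is the vector of partial sums of the open constraints, and we store the best profit for each state. Check each constraint when its last variable is fixed. The partial sums are integers of absolute value $n^{O(1)}$, so there are $2^{(\log n)^{O(1)}}$ states. ∎

### 6.2 Proof of Theorem 2

Assume that the items can be packed in Q. If any step below fails, we report that they cannot.

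Leftovers are harder to handle here, because needles of negligible area may point in all directions. We enlarge the items in advance, so that the area of a needle accounts for the cost of reinserting it.

Call an item *flat* if its x-extent is at least its y-extent. We describe the flat items; the others are treated in the same way with the axes exchanged. A flat item P has x-extent ℓ≤4, spine slope θ∈[−1,1], and thickness w. We have ℓw≤2|P|, and hence w≤2ℓ. In this section P is *long* if ℓ>ε, and *short* otherwise.

We use the following arrangement from [4]. Sort some flat items by slope, $\theta_1\le\dots\le\theta_r$. Place the left sides of their parallelograms one above another on a vertical line, in this order. The parallelograms do not overlap. If all x-extents are at most ℓ, this *fan* lies in a parallelogram of slope $\theta_1$, x-extent ℓ and thickness
$$w_1+\dots+w_r+\ell(\theta_r-\theta_1). \tag{6}$$

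*Step 1: enlarge.* Divide the long items into classes by $\lfloor\log_{1+\varepsilon}\ell\rfloor$. Sort each class by slope as $P_1,P_2,\dots$, and define weights
$$a_1=1,\qquad a_s=w_s+w_{s-1}+4(\theta_s-\theta_{s-1})\quad(s\ge2).$$

The number of classes depends only on ε, and the long items have total thickness at most 16/ε. So the total weight, over flat and non-flat items, is at most some H=H(ε)≥1.

Put η=ε/H, and add a vertical segment of length $\eta a_s$ to $P_s$. By Lemma 4(a), the enlarged instance can be packed in $Q+[0,\varepsilon]^2\preceq(1+\varepsilon)Q$.

*Step 2: pack almost everything.* Apply Lemma 11 to the enlarged instance and (1+ε)Q. Choose ζ≤ε so that the omitted area is at most $\varepsilon^2\eta$.

An enlarged long item has area at least $\varepsilon\eta a_s$. So the omitted long items have total weight at most ε<1. In particular, the first item of every class is packed.

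*Step 3: reinsert the long items.* Scale the packing by 1+ε. Consider a maximal run $P_{q+1},\dots,P_r$ of omitted items in a class, so that $P_q$ is packed. The spine of the scaled copy of $P_q$ has x-extent at least that of every item in the class.

Add to this copy a vertical segment of length $a_{q+1}+\dots+a_r$. By (6), the result contains the fan of $P_q,\dots,P_r$. Over all runs, the added lengths sum to at most ε. So Lemma 4(a) makes room for all runs at a cost of a factor 1+O(ε).

*Step 4: reinsert the short items.* The omitted short flat items have total area at most ε², and each has w≤2ε. Sort them by decreasing x-extent. Split them greedily into groups of total thickness between ε and 3ε; the last group may have less.

The fan of a group fits in a column of height 5ε, whose width is the largest x-extent in the group. The first column has width at most ε. Every later column has width at most $\varepsilon^{-1}\sum\ell w$, where the sum is over the preceding group.

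The total width is therefore at most ε+2ε²/ε=3ε. Add this 3ε×5ε box to the packing by Lemma 4(b), and do the same for the non-flat items. All items are now packed in (1+O(ε))Q. ∎

## 7. Proof of Corollary 3

Let $Q^*$ be an optimal container. It suffices to list candidates among which some Q satisfies $Q^*\preceq Q\preceq(1+\varepsilon)Q^*$, after rotating $Q^*$ in the rigid model. For each candidate we run Theorem 1 with b=1 and unit profits, or Theorem 2. We return the best packing that contains all items.

The width and diameter of $Q^*$ lie between $2^{-L^{O(1)}}$ and $2^{L^{O(1)}}$. For rectangles and squares, take all side lengths in this range that are powers of 1+ε.

For a convex container, John's theorem and (4) show that, up to an allowed motion, $Q^*=BX$. Here B is a base matrix, and X lies between the disks of radii 1/4 and 8 about the origin. Let Y be the convex hull of the grid squares of side ε/8 that meet X. Then X⊆Y⊆(1+ε)X, and the number of possible Y depends only on ε. The candidates are the polygons BY.

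In the rigid model θ=0, so there are $L^{O(1)}$ choices of B.

In the translational model, first apply the affine normalization of Section 6 to $\operatorname{conv}\bigcup_P(P-P)$. This changes all areas by the same factor. Every item then has diameter O(1), so $|Q^*|=O(n)$. The set $Q^*-Q^*$ contains the unit square, so $Q^*$ has width Ω(1). By (1), its diameter is O(n). Hence |i| and |j| are O(log n), and there are $n^{O(1)}$ choices of B. ∎
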